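\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gm}{\mathfrak m}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\on}{\operatorname}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Harm}{\on{Harm}}
\newcommand{\Conf}{\on{Conf}}
\newcommand{\Arc}{\on{Arc}}
\newcommand{\Pic}{\on{Pic}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\GL}{\on{GL}}
\newcommand{\tr}{\on{tr}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\sgn}{\on{sgn}}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}
\newtheorem{Lm}{Lemma}
\newtheorem{Cor}{Corollary}
\newcommand{\Sect}[1]{\bigskip\bigskip\centerline{\scshape #1}\nopagebreak}
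\newcommand{\Par}[1]{\par\medskip\noindent #1\ \ }
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1.}}

\begin{document}
\title{Signs of Waldspurger periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be an everywhere unramified cuspidal eigenform for $\on{PGL}_2$ on a curve $X$ over $\Fq$, with infinite monodromy and nonzero central value. Its Waldspurger period along a double cover $Y\to X$ is a square root of a central $L$-value. We study the sign of this square root when $q$ is fixed and the genus of $Y$ grows. We prove that each sign occurs with frequency within $\eps$ of $1/2$, once $q$ is large in terms of $\eps$ and the genus of $X$. This is a function field form of the Bruinier--Kohnen conjecture.

We also obtain, for large $q$, a power saving in every odd moment of the periods, and we show that few quadratic twists have a zero abnormally close to the central point. The proofs rest on two vanishing theorems for the homology of surface braid groups.
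\end{abstract}

\Sect{1. Introduction and main results}

\Par{1.0} Waldspurger's formula determines a toric period up to sign. This paper is about the sign.

Let $X$ be a smooth projective geometrically connected curve of genus $g\ge 2$ over $\Fq$, with $q$ odd. Let $f$ be a real-valued, everywhere unramified cuspidal Hecke eigenform for $\GL_2$ with trivial central character. We view it as a function on rank two vector bundles, and write $E$ for the corresponding local system. For a ramified double cover $\phi:Y\to X$ with quadratic character $\chi_Y$, put
$$
W(Y)=\sum_{B\in \Pic(Y)/\phi^*\Pic(X)} f(\phi_*B).
$$
By the theorem of Waldspurger \cite{Wa}, proved over function fields in \cite{CW}, \cite{Q}, the number $W(Y)^2$ is a positive multiple of $L(\frac12,E)L(\frac12,E\otimes\chi_Y)$.

Lysenko \cite{Ly} replaced $W(Y)$ by the cohomology of an automorphic sheaf. For \'etale covers he identified its tensor square with a geometric $L$-function. He also predicted, in the case of Bessel periods, that such cohomology is a sum of two half-spin representations; see \cite{BSV}, \cite{LW}, \cite{ChW} for the later development of this idea. In these terms the sign of $W(Y)$ records a lifting of Frobenius to a spin group, which the $L$-function does not see.

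Under the theta correspondence, toric periods become Fourier coefficients of forms of half-integral weight. Bruinier and Kohnen \cite{BK} conjectured that the signs of such coefficients are equidistributed. Over $\mathbb Q$ this is open even under GRH, from which Lester and Radziwi\l\l\ \cite{LR} derived a positive proportion of sign changes. We prove the analogous statement for $W(Y)$ in the regime of \cite{EVW}: the field is fixed, the discriminant tends to infinity, and the frequencies are correct up to an error which tends to zero as $q$ grows.

Fix $\infty\in X(\Fq)$ and a uniformizer $t$ at $\infty$. For odd $n$, let $\cH_n(\Fq)$ be the set of double covers whose local field at $\infty$ is $\Fq((\sqrt t))$ and whose branch divisor is $\infty+D$ with $\deg D=n$. These play the role of imaginary quadratic fields. Write $\PP$ and $\EE$ for probability and expectation with respect to the uniform measure on this set. We assume throughout:
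\begin{itemize}
\item[(A)] $E$ is geometrically irreducible, and its geometric monodromy group is infinite;
\item[(B)] $L(\frac12,E)\ne 0$.
\end{itemize}
If (B) fails then all the periods vanish.

Our main result is Theorem~\ref{Th_signs}. For every $\eps>0$ there is $q_0(g,\eps)$ such that, for $q>q_0$ and all large odd $n$,
$$
\Big|\,\PP(W(Y)>0)-\frac12\,\Big|<\eps
\qquad\mbox{and}\qquad
\Big|\,\PP(W(Y)<0)-\frac12\,\Big|<\eps .
$$

Two further results come out of the proof. Normalize the period as
$$
c(Y)=\sgn(W(Y))\,L(\tfrac12,E\otimes\chi_Y)^{1/2}.
$$
Theorem~\ref{Th_moments} says that for every odd $k$
$$
\sum_{Y\in\cH_n(\Fq)}c(Y)^k\ll_{f,k} 2^{(k+1)n}q^{3n/4},
$$
the number of terms being of order $q^n$. A similar bound holds when $D$ is restricted to be prime. Theorem~\ref{Th_zeros} concerns the zeros of $L(s,E\otimes\chi_Y)$. The probability of finding one within $\eps$ mean spacings of the central point is $O_g(\eps)$, for all $\eps\gg_g q^{-1/40}$.

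We do not prove that the frequencies tend exactly to $1/2$ for any single $q$. Nor do we treat ramified $f$ or finite monodromy.

\Par{1.1 {\scshape General notation}} Fix a prime $\ell\nmid q$ and an isomorphism $\bar{\mathbb Q}_\ell\simeq\CC$. Sheaves over $\Fq$ are Weil sheaves, and half Tate twists use the positive square root of $q$. Put $X^\circ=X-\infty$. We write $\Conf_n$ for the space of unordered configurations of $n$ distinct points. If $V$ carries a nondegenerate quadratic form, then $\Harm^aV$ is the space of harmonic tensors, so that
$$
\Sym^aV\simeq\Harm^aV\oplus\Sym^{a-2}V.
$$

\Par{1.2 {\scshape Other results and ideas of proofs}}

\Par{1.2.1 {\scshape The period sheaf}} The twisted $L$-functions are the characteristic polynomials of Frobenius on an orthogonal local system $V$ over the space $\cH_n$ of covers. By Lysenko's acyclicity theorem, the periods come from a local system $\cP$ whose square is a multiple of $\wedge V$.

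Choose a simple closed curve on which the holonomy of $E$ has an eigenvalue $\alpha$ of infinite order, and move one branch point along it. Up to roots of unity, the eigenvalues of this braid are integral powers of $\alpha$ on tensors in $V$, and are $\alpha^{\pm1/2}$ on $\cP$. So the braid has no invariants in their tensor product. We deduce that the homology of this product vanishes below degree $n/2$ (Theorem~\ref{Th_spin}). Related vanishing theorems for braided vector spaces are due to Ellenberg and Shusterman \cite{ES} and to Ma \cite{Ma}.

\Par{1.2.2 {\scshape Uniform stability}} The sign is discontinuous where Frobenius has the eigenvalue $1$. To show that few covers lie near this locus we must average very high powers of Frobenius. When $q\to\infty$ first, this is done by equidistribution \cite{K}. For fixed $q$, the results on Selmer groups in \cite{EL} bear on exact vanishing, but not on nearby zeros.

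For quadratic Dirichlet $L$-functions such averages follow from \cite{BDPW} and the uniform twisted stability theorem of \cite{MPPR}; see \cite{Wg}. That theorem uses the arithmeticity of the monodromy group and Borel's work on its cohomology. We prove stability with coefficients in $\Sym^aV\otimes\wedge^bV$, in a range independent of $a$ (Corollary~\ref{Cor_stab}). The only information on monodromy that we use is the Zariski closure of the braids supported in an annulus. This gives the second vanishing result, Theorem~\ref{Th_harm}.

\Par{1.2.3 {\scshape Signs}} Finally we approximate $\sgn c(Y)$ in the mean by $c(Y)$ times a long mollifier, and apply Theorem~\ref{Th_spin}. The short part of the mollifier follows Soundararajan \cite{So}, Harper \cite{H}, and Lester and Radziwi\l\l\ \cite{LR}.

\Sect{2. The period sheaf}

\Par{2.1} For odd $n$, let $\cH_n$ be the scheme classifying a divisor $D\in\Conf_n(X^\circ)$, a square root of the line bundle $\mathcal O(D+\infty)$, and a vector in its fibre at $\infty$ whose square is $t^{-1}$. It is finite \'etale of degree $2^{2g}$ over $\Conf_n(X^\circ)$ and carries a universal double cover. Its set of $\Fq$-points is the one described in 1.0. A positive proportion of the divisors in a complete linear system of large degree are reduced and avoid $\infty$. Hence $\#\cH_n(\Fq)\gg_X q^n$ for large $n$.

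Let $V$ be the local system on $\cH_n$ whose fibre is the anti-invariant part of the geometric cohomology $H^1(Y,\phi^*E)(\frac12)$. It is orthogonal, pure of weight zero, and of rank
$$
N=2n+4g-2.
$$
Write $\Theta=\Theta_Y$ for Frobenius on this fibre, so that $c(Y)^2=\det(1-\Theta)$. Since $E$ is unramified with trivial determinant, the root number of $E\otimes\chi_Y$ is the square of that of $\chi_Y$. Hence $\det\Theta=1$.

\begin{Pp}\label{Pp_sheaf}
For odd $n>4g$ there is a local system $\cP=\cP^0\oplus\cP^1$ on $\cH_n$, pure of weight zero, with the following properties.

i) On $\cH_n(\Fq)$ the function $c$ is a constant multiple of $\tr(\Fr,\cP^0)-\tr(\Fr,\cP^1)$. The absolute value of the constant is independent of $n$.

ii) There is $\kappa'>0$, independent of $n$, such that $\tr(u,\cP)^2=\kappa'\det(1+u,V)$ for every $u$ in the geometric fundamental group. In particular $\on{rk}\cP\ll_g 2^n$.
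\end{Pp}
\begin{proof}
Let $\Aut_E$ be the automorphic sheaf of $E$, normalized by its Whittaker model (\cite{Dr}, \cite{FGV}). It is a pure perverse sheaf on $\on{Bun}_2$. For $e=0,1$, let $\Pic^e\to\cH_n$ classify line bundles of degree $e$ on $Y$ trivialized at the point over $\infty$. The map $B\mapsto\phi_*B$ to $\on{Bun}_2$ is smooth (\cite{Ly}, 6.1.1). The inverse image of $\Aut_E$ is universally locally acyclic over $\cH_n$ (\cite{Ly}, Theorem~3).

This inverse image is a shifted pure perverse sheaf. It is equivariant under the Jacobian of $X$, because $\det E$ is trivial. So it descends to $\Pic^e/\on{Jac}X$, which is smooth and proper over $\cH_n$. The higher direct images $R^{i,e}$ on $\cH_n$ are lisse. By \cite{De} they are pure of weight $w+i$, with $w$ independent of $i$ and $e$. Let $t^e$ be the trace function of $\sum_i(-1)^i[R^{i,e}]$.

We use Waldspurger's formula (\cite{CW}, \cite{Q}) in the following form. Over $\mathbb F_{q^r}$, an unramified eigenform with trivial central character, eigenvalue $E'$ and first Whittaker coefficient $a_1$ satisfies
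$$
W(Y)^2=\kappa\, a_1^2\, q^{r(n/2+d_0)}L(\tfrac12,\phi^*E'),
$$
where $\kappa>0$ and $d_0$ depend only on $g$. Indeed, for the spherical vector and the maximal order, each normalized local integral is the volume of the units, also at the places ramified in $Y$. The Rankin--Selberg formula then cancels the Petersson norm against the adjoint $L$-value.

The trace function of $\Aut_E$ over $\mathbb F_{q^r}$ is $(-1)^{\deg}$ times an eigenform for $E$. The sign comes from the shift in the Hecke property. For this form $a_1^2$ is the $r$-th power of a constant. Apply the formula to it and to its twist by $(-1)^{\deg}$. After multiplying Frobenius on the $R^{i,e}$ by a scalar, we obtain over every finite extension
\begin{equation}\label{eq_wald}
(t^0\pm t^1)^2=\kappa\det\big(1\pm\Fr,\ H^1(X,E)(\tfrac12)\oplus V\big).
\end{equation}

By Chebotarev's theorem this is an identity in the complexified Grothendieck ring of local systems. That ring is reduced and graded by weight. Take the upper sign in (\ref{eq_wald}) and compare the terms of highest and of lowest weight. We find that $R^{i,0}\oplus R^{i,1}$ is nonzero for just one $i$, and then has weight zero. Put $\cP^e=R^{i,e}$ for this $i$. The upper sign now gives ii), and the lower sign together with (B) gives i).
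\end{proof}

\Par{2.2} Let $\gm$ be a reduced divisor on $X^\circ$, and let $\cH_n^\gm\subset\cH_n$ be the open set where $D$ avoids $\gm$. Lift $X$, the point $\infty$ with its tangent vector, and the geometric points of $\gm$ to the Witt vectors of $\bar{\mathbb F}_q$. Embed this ring in $\CC$.

The ordered configuration space of $X^\circ-\gm$ is the complement of a relative normal crossings divisor in its Fulton--MacPherson compactification. Call a local system on $\cH_n^\gm$ {\it tame} if its direct image, pulled back to the ordered configuration space, is tame along this divisor. A tame local system extends over the Witt vectors (\cite{LO}, Corollary~A.12). Its cohomology with compact supports is the same on the special and on the complex fibre (\cite{SGA}, XIII, 2.1.11).

The sheaf $E$ extends over the Witt vectors, hence so does $V$. So $V$ is tame by Abhyankar's lemma. An element of wild inertia has finite odd order on $\cP$, and by Proposition~\ref{Pp_sheaf}~ii) its trace is $\pm\on{rk}\cP$. It therefore acts trivially, and $\cP$ is tame as well.

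\begin{Lm}\label{Lm_trace}
Let $\cF$ be a tame local system on $\cH_n^\gm$, pure of weight zero. If $H_i(\cH_n^\gm(\CC),\cF)=0$ for all $i<d$, then
$$
\Big|\sum_{Y\in\cH_n^\gm(\Fq)}\tr(\Fr_Y,\cF)\Big|\le 2^{n+4g+\deg\gm}\,(\on{rk}\cF)\,q^{n-d/2}.
$$
\end{Lm}
\begin{proof}
The complex curve $X^\circ-\gm$ is the disjoint union of an open disc and $e=2g+\deg\gm$ open arcs. The Fox--Neuwirth decomposition of $\Conf_j(\mathbb R^2)$ has at most $2^j$ cells. So $\Conf_n(X^\circ-\gm)$ is partitioned into at most
$$
\sum_j\binom{j+e-1}{j}2^{n-j}\le 2^{n+e}
$$
cells. Passing to the cover of degree $2^{2g}$ bounds the total dimension of $H^*_c$. Since $H_c^{2n-i}\simeq H_i$, the assertion follows from the trace formula and \cite{De}.
\end{proof}

\begin{Lm}\label{Lm_curve}
There is a nonseparating simple closed curve on $X(\CC)$ along which $E$ has eigenvalues $\alpha^{\pm1}$, where $\alpha$ is not a root of unity.
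\end{Lm}
\begin{proof}
The monodromy of $E$ lies in $\on{SL}_2(K)$ for a finite extension $K$ of $\mathbb Q_\ell$. The quadratic extensions of $K$ contain only finitely many roots of unity. So if the lemma fails, the traces along nonseparating simple closed curves form a finite set.

The coordinate ring of the character variety is generated by the traces of finitely many such curves. One may take the ordered products of distinct optimal generators (\cite{BGMW}, 2.2 and 2.4), which are simple and have nonzero homology classes. Thus $E$ has a finite orbit under the mapping class group. By (\cite{BGMW}, Theorem~A), a semisimple $\on{SL}_2$-local system with finite orbit in genus at least two has finite monodromy. This contradicts (A).
\end{proof}

\Sect{3. Braids in an annulus}

\Par{3.1} Sections 3 and 4 are topological. Let $\Sigma$ be a compact connected oriented surface, $\partial$ one of its boundary circles, and $*\in\partial$. Put $G_n=\pi_1(\Conf_n\Sigma)$. As base configuration take points $x_1,\ldots,x_n$ in consecutive annuli $A_1,\ldots,A_n$ parallel to $\partial$, with $A_n$ adjacent to $\partial$. For $m\le n$, the braids supported outside $A_{m+1}\cup\dots\cup A_n$ form a copy of $G_m$.

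Let $T_j$ be the braid which moves $x_j$ once around $A_j$. Let $\sigma_j$ be the half-twist exchanging $x_j$ and $x_{j+1}$. For $j>m$ both commute with $G_m$. With suitable orientations,
\begin{equation}\label{eq_JM}
T_j=\sigma_jT_{j+1}\sigma_j.
\end{equation}

Let $\Arc_p(n)$ be the set of isotopy classes of systems of $p$ arcs, disjoint away from $*$, which join $*$ to $p$ distinct marked points. The arcs are ordered by the way they leave $*$. The group $G_n$ acts transitively on $\Arc_p(n)$ with stabilizer $G_{n-p}$. The chain complex $\CC[\Arc_\bullet(n)]$, which includes $p=0$, is exact in degrees $p<n$ (\cite{HW}, Proposition~7.2; see also \cite{RW}, 5.6). So for each $G_n$-module $M$ there is a spectral sequence
\begin{equation}\label{eq_arc}
E^1_{p,j}=H_j(G_{n-p},M),
\end{equation}
which converges to zero in total degrees less than $n$. The differential $E^1_{1,j}\to E^1_{0,j}$ is the natural map. Up to sign, $E^1_{2,j}\to E^1_{1,j}$ is $1-\sigma_{n-1}^{\pm1}$ followed by the natural map.

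\begin{Lm}\label{Lm_vanish}
If $T_j-1$ is invertible on $M$ for $1\le j\le n$, then $H_i(G_n,M)=0$ for $2i<n$.
\end{Lm}
\begin{proof}
Use induction on $i$. If $p\ge2$ and $p+j=i+1$, then $2j<n-p$, so $E^1_{p,j}=0$. Hence $H_i(G_{n-1},M)\to H_i(G_n,M)$ is surjective. The element $T_n$ centralizes $G_{n-1}$ and acts trivially on the target. So this map kills the image of $T_n-1$, which is the whole source.
\end{proof}

\Par{3.2} Let $S$ be $X(\CC)$ with an open disc around $\infty$ removed, and let $*\in\partial S$. A {\it sign character} for a finite set $D\subset S$ is a homomorphism $\eta:\pi_1(S-D,*)\to\{\pm1\}$ which is nontrivial around each point of $D$. We also view $\eta$ as a local system trivialized at $*$.

For $n$ of either parity, let $\cH_n(\CC)$ be the space of pairs $(D,\eta)$ with $|D|=n$. Let $V$ be the local system on it with fibre $H_1(S-D,E\otimes\eta)$. It has rank $N=2n+4g-2$ and carries the intersection form. For odd $n$ these are the objects of Section~2. Pushing a new point into $S$ next to $*$ extends $\eta$ uniquely. This gives the {\it stabilization} map $\cH_n(\CC)\to\cH_{n+1}(\CC)$, covered by an injection of the local systems $V$.

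Move the curve of Lemma~\ref{Lm_curve} so that it meets $S$ in an arc $\gamma$ avoiding $*$. From now on $\Sigma$ is the complement in $S$ of an open band around $\gamma$, and $\partial$ is its boundary circle through $*$. The surface $\Sigma$ is connected, and $E$ has eigenvalues $\alpha^{\pm1}$ on both of its boundary circles.

Filter $\Conf_n S$ by the number $m$ of points on $\gamma$. The $m$-th stratum is homotopy equivalent to $\Conf_{n-m}\Sigma$ and has a trivial normal bundle of rank $m$. For a local system $\cF$ on $\Conf_nS$ we get a spectral sequence, compatible with stabilization,
\begin{equation}\label{eq_cut}
E^1_{m,j}=H_j(G_{n-m},\cF)\ \Longrightarrow\ H_{m+j}(\Conf_nS,\cF).
\end{equation}

To study its terms, fix a finite set $D_0\subset\gamma$. Let $D=\{x_1,\ldots,x_n\}\subset\Sigma$, let $\eta$ be a sign character for $D\cup D_0$, and put $V_n=H_1(\Sigma-D,E\otimes\eta)$. The local system $E\otimes\eta$ has no homology on the boundary circles of $\Sigma$ and of the $A_j$, nor around the points of $D$. So $V_n$ is a nondegenerate subspace of $H_1(S-D-D_0,E\otimes\eta)$. The Mayer--Vietoris sequence gives an orthogonal decomposition
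$$
V_n=V_0\oplus B_1\oplus\dots\oplus B_n,\qquad B_j=H_1(A_j-x_j,E\otimes\eta),
$$
with $\dim V_0=4g-4$. On the annuli $E$ is the sum of its two eigenlines. Accordingly $B_j=B_j^+\oplus B_j^-$ is a sum of two dual isotropic lines. Put $B_{m,n}=B_{m+1}\oplus\dots\oplus B_n$. The group $\GL_{n-m}=\GL(\oplus_{j>m}B_j^+)$ acts on $B_{m,n}$ by isometries.

\begin{Lm}\label{Lm_annulus}
i) The braid $T_j^2$ fixes $\eta$. With a suitable labelling, it acts on $B_j^\pm$ by $\alpha^{\pm2}$. It acts trivially on the orthogonal complement of $B_j$ in $H_1(S-D-D_0,E\otimes\eta)$.

ii) The group generated by the $T_j^2$ and $\sigma_j$ with $j>m$ fixes $\eta$ and acts trivially on $V_m$. It acts on $B_{m,n}$ through a Zariski dense subgroup of $\GL_{n-m}$.
\end{Lm}
\begin{proof}
i) The braid $T_j$ changes the holonomy of $\eta$ by a sign along each path crossing $A_j$. So $T_j^2$ lifts to $E\otimes\eta$ as the identity outside $A_j$. On the fundamental group of $A_j-x_j$, based on the side of $\partial$, the braid $T_j$ acts as conjugation by a boundary circle. Hence it acts on $B_j^\pm$ by the holonomy of that circle or by its inverse.

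ii) On the double cover, $\sigma_j$ is the Dehn twist along a curve on which $E$ is trivial. So it fixes $\eta$, it is unipotent, and it acts only on $B_j\oplus B_{j+1}$, where it preserves the decomposition by eigenlines of $E$.

Consider its matrix on $B_j^+\oplus B_{j+1}^+$. The braids $T_j$ and $T_{j+1}$ preserve $\eta|_{\Sigma-D}$. Their matrices are $\on{diag}(\pm\alpha,\pm1)$ and $\on{diag}(\pm1,\pm\alpha)$. If $\sigma_j$ were upper or lower triangular, these two diagonals would agree by (\ref{eq_JM}). So both off-diagonal entries of $\sigma_j$ are nonzero.

By i) the Zariski closure contains the diagonal torus. Its Lie algebra contains $\sigma_j-1$, and therefore contains the root vectors $E_{j,j+1}$ and $E_{j+1,j}$. The assertion follows.
\end{proof}

\begin{Th}\label{Th_spin}
Let $n>4g$ be odd, let $\rho$ be an algebraic representation of $\on O_N$, and let $\tau$ be a representation of the symmetric group of $D$. Then
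$$
H_i(\cH_n(\CC),\cP\otimes\rho(V)\otimes\tau)=0\qquad\mbox{for } 2i<n.
$$
\end{Th}
\begin{proof}
Let $\cF$ be the direct image of the coefficient system on $\Conf_nS$. By (\ref{eq_cut}) and Lemma~\ref{Lm_vanish}, it suffices to show that on each stratum no $T_j$ has the eigenvalue $1$ on $\cF$.

Put $u=T_j^{2d}$. Take $d$ so divisible that $\alpha^d$ and the eigenvalues of $u$ on $\cP$, for all $\eta$, generate a torsion-free group. By Proposition~\ref{Pp_sheaf}~ii) and Lemma~\ref{Lm_annulus}~i),
$$
\tr(u^k,\cP)^2=\kappa'\,2^{N-2}(\alpha^{dk}+\alpha^{-dk})^2\qquad(k\in\mathbb Z).
$$
The group algebra of a torsion-free abelian group is a domain. It follows that the eigenvalues of $u$ on $\cP$ are $\alpha^{\pm d}$. Those on $\rho(V)\otimes\tau$ are powers of $\alpha^{2d}$. So every eigenvalue of $u$ on $\cF$ is an odd power of $\alpha^d$, and is different from $1$.
\end{proof}

\Sect{4. Uniform stability}

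\Par{4.1} For a vector space $U$ put $F(U)=\Sym U\otimes\wedge U$. We say that $\Sym^aU\otimes\wedge^bU$ has {\it codegree} $\dim U-b$. Codegree is nonnegative, and it is additive under $F(U\oplus U')=F(U)\otimes F(U')$.

Keep the notation of 3.2 and consider the $G_n$-modules
$$
M_n=\bigoplus_\eta F(V_n).
$$
Stabilization preserves $a$ and $b$, so it raises the codegree by $2$. We call it bijective in codegree $x$ if it maps the part of codegree $x$ bijectively onto the part of codegree $x+2$.

\begin{Pp}\label{Pp_stab}
The stabilization $H_i(G_n,M_n)\to H_i(G_{n+1},M_{n+1})$ is bijective in every codegree $x\ge 4g+8i$.
\end{Pp}

The range does not involve $a$. We will use the following observation twice.

\begin{Lm}\label{Lm_triangular}
Assume Proposition~\ref{Pp_stab} for a given $i$. Let $Q$ be a trivial module. Suppose given equivariant maps $V_n\oplus Q\to V_{n+1}\oplus Q$ which extend $V_n\subset V_{n+1}$ and induce the identity on the quotient $Q$. Then the induced map on $H_i$ with coefficients in $\oplus_\eta F(V_n\oplus Q)$ is bijective in codegrees $x\ge 4g+8i+\dim Q$.
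\end{Lm}
\begin{proof}
The source is $H_i(G_n,M_n)\otimes F(Q)$, and similarly for the target. The map is triangular for the degree in $F(Q)$. Its diagonal entries are stabilization maps in codegrees at least $x-\dim Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pp_stab}]
The sign $(-1)^n\eta(\partial)$ is preserved by $G_n$ and by stabilization, so we treat its two values separately. The spaces $B_j$, and the action on them in Lemma~\ref{Lm_annulus}~ii), are then independent of $\eta$. As a $G_m$-module, $M_n=M_m\otimes F(B_{m,n})$ with trivial action on the second factor.

\Step 1 Define a graded linear category $\cA$ with objects $0,1,2,\ldots$ by taking coinvariants:
$$
\cA(m,n)=F(B_{m,n})_{\GL_{n-m}}\quad(m\le n),\qquad \cA(m,n)=0\quad(m>n).
$$
Composition is multiplication, and the grading is by codegree. Let $s\in\cA(n,n+1)$ be the class of $1$. We claim that $s:\cA(m,n)\to\cA(m,n+1)$ is bijective in codegrees $x\ge1$.

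Write $B_{m,n}=U\oplus U^*$. By Pieri's rule, $F(U)=\oplus_\lambda S_\lambda U\otimes C_\lambda$. Here $\lambda$ runs through the hooks, $S_\lambda$ is the Schur functor, and $C_\lambda$ is independent of $U$. The pairings $S_\lambda U\otimes S_\lambda U^*\to\CC$ identify $\cA(m,n)$ with the sum of $C_\lambda\otimes C_\lambda$ over the hooks with at most $n-m$ rows. Under this identification $s$ is the evident inclusion.

Its cokernel comes from hooks with exactly $e=n+1-m$ rows. Such a hook occurs in $\Sym^a\otimes\wedge^b$ only if $b\ge e-1$. So the cokernel has exterior degree at least $2e-2$, that is, codegree at most $2$. This proves the claim.

Passing to cokernels of maps between free modules, we obtain:
\begin{itemize}
\item[($*$)] if a graded $\cA$-module has generators and relations in codegrees less than $x_0$, then $s$ is bijective on it in all codegrees $x\ge x_0$.
\end{itemize}

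\Step 2 Put $H(n)=H_i(G_n,M_n)$. The natural map
$$
H(m)\otimes F(B_{m,n})=H_i(G_m,M_n)\to H(n)
$$
is invariant under the centralizer of $G_m$ in $G_n$. By Lemma~\ref{Lm_annulus}~ii) it factors through $H(m)\otimes\cA(m,n)$. So $H$ is a graded $\cA$-module.

\Step 3 We now argue by induction on $i$. Fix a codegree $x\ge 4g+8i$. Since $x\le\dim V_n$, we may assume $n\ge4i+2$. Compare the spectral sequences (\ref{eq_arc}) for $M_n$ and $M_{n+1}$.

The inclusion $\CC[\Arc_\bullet(n)]\to\CC[\Arc_\bullet(n+1)]$ is $G_n$-equivariantly homotopic to zero. The homotopy adjoins a fixed arc to the new point. So the induced map on each row of $E^1$ is homotopic to zero.

On the term $E^1_{p,j}$, this map is the stabilization for the surface obtained by cutting $\Sigma$ along $p$ arcs. That surface is homeomorphic to $\Sigma$. Its first homology is a nondegenerate subspace of $V_n$, and after stabilization a nondegenerate subspace of $V_{n+1}$. In both cases the quotient is the same trivial module of dimension $2p$, with one copy of the fibre of $E$ for each arc. So Lemma~\ref{Lm_triangular} applies. If $j<i$ and $p\le i+3-j$, then
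$$
x-2p\ \ge\ 4g+8i-2(i-j)-6\ \ge\ 4g+8j,
$$
and the map on $E^1_{p,j}$ is bijective.

If a null-homotopic chain map is bijective in degrees $p$ and $p+1$, then its source is exact in degree $p$. Hence $E^2_{p,j}=0$ for $j<i$ and $p\le i+2-j$. The spectral sequence converges to zero in degrees $i$ and $i+1$, so $E^2_{0,i}=E^2_{1,i}=0$. Thus in codegrees $x\ge4g+8i$ we have an exact sequence
\begin{equation}\label{eq_pres}
H(n-2)\otimes F(B_{n-2,n})\to H(n-1)\otimes F(B_n)\to H(n)\to0,
\end{equation}
whose first map is $1-\sigma_{n-1}^{\pm1}$ followed by multiplication.

\Step 4 Let $\tilde H$ be the $\cA$-module defined by all the generators and relations of $H$ in codegrees less than $4g+8i$. The map $\tilde H\to H$ is bijective in those codegrees. We show by induction on $n$ that it is bijective in the others as well.

In the other codegrees, $\tilde H(n)$ is a quotient of $\tilde H(n-1)\otimes F(B_n)=H(n-1)\otimes F(B_n)$. The image of the first map of (\ref{eq_pres}) vanishes in $\tilde H(n)$, because $\sigma_{n-1}$ acts trivially on $\cA(n-2,n)$. So we get a surjection $H(n)\to\tilde H(n)$, which is inverse to the given map. Therefore $H=\tilde H$, and ($*$) completes the induction on $i$.
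\end{proof}

\begin{Cor}\label{Cor_stab}
If $N-b\ge4g+8i+10$, then for every $a$ stabilization gives an isomorphism
$$
H_i(\cH_n(\CC),\Sym^aV\otimes\wedge^bV)\simeq H_i(\cH_{n+1}(\CC),\Sym^aV\otimes\wedge^bV).
$$
\end{Cor}
\begin{proof}
Use (\ref{eq_cut}). On the $m$-th stratum $V=V_{n-m}\oplus Q$. Here $Q\simeq H_1(S-D,\Sigma-D)$ is a trivial module of dimension $2m+2$, unchanged by stabilization. By Lemma~\ref{Lm_triangular}, stabilization is bijective on $E^1_{m,j}$ for $m+j\le i+1$.
\end{proof}

\Par{4.2} It remains to study these groups when $n$ is large compared with $a$ and $b$.

\begin{Pp}\label{Pp_stable}
Let $a\ge2b+4i+8$. For all sufficiently large $n$,
$$
H_i(\cH_n(\CC),\Sym^aV\otimes\wedge^bV)\simeq H_i(\cH_n(\CC),\Sym^{a+2}V\otimes\wedge^bV).
$$
\end{Pp}
\begin{proof}
Put $k=a+b$. Let $\cY_a$ be the space of triples $(D,\eta,y)$, where $y$ is a $k$-tuple of interior points of $S-D$. Give it the coefficients $\otimes_j(E\otimes\eta)_{y_j}$. Its fibre over $(D,\eta)$ has homology $V^{\otimes k}$, placed in degree $k$. So the first group in the statement is the space of $(\sgn\boxtimes1)$-coinvariants of $\mathfrak S_a\times\mathfrak S_b$ in $H_{k+i}(\cY_a)$. Stratify $\cY_a$ by the partition of $y$ into blocks of coinciding points.

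\Step 1 Let $\cY_a^{odd}$ be the open set where some block has odd size. A stratum in it fibres over the space of positions of the blocks. On a fibre, the coefficients are a multiple of the tensor product of the fibres of $\eta$ at the odd blocks. Moving a point of $D$ around one odd block acts by $-1$. Apply Lemma~\ref{Lm_vanish} to the surface obtained by removing discs around the blocks. It shows that the fibre has no homology below degree $n/2$. So for large $n$ we may replace $\cY_a$ by the pair $(\cY_a,\cY_a^{odd})$.

\Step 2 Consider a stratum all of whose blocks are even. It has complex codimension at least $k/2$. So it contributes to $H_{k+i'}$ through its homology in a degree at most $i'$.

Say that a block has type $(a',b')$ if it contains $a'$ of the first $a$ points and $b'$ of the others. After taking coinvariants, such a block carries the coefficients $\wedge^{a'}E\otimes\Sym^{b'}E$. So only blocks with $a'\le2$ matter. At most $b$ blocks have $b'>0$. Hence the number $e$ of blocks of type $(2,0)$ satisfies
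$$
e\ge(a-2b)/2\ge2(i+2).
$$
These blocks have trivial coefficients, and exchanging two of them is an even permutation. Forgetting them is therefore a fibration, with coefficients pulled back from the base. Its fibre is $\Conf_e$ of a connected open surface.

\Step 3 Enlarge $S$ by a disc $U$ attached along a boundary interval. This gives an open embedding of pairs
$$
(\cY_a,\cY_a^{odd})\times(U^2,U^2-\on{diag})\to(\cY_{a+2},\cY_{a+2}^{odd}).
$$
The second factor has $H_2=E\otimes E$. Multiply by a generator of $\wedge^2E$ and pass to coinvariants. We obtain a map of degree $2$ which respects the stratifications. It adds one block of type $(2,0)$, and it induces a bijection between the types of strata which contribute.

On the fibres of Step~2 it is the map $\Conf_e\to\Conf_{e+1}$. By (\cite{Se}, Proposition~A.1) this is bijective on $H_j$ for $2j\le e$. So on every stratum we have an isomorphism in degrees at most $i+1$. The spectral sequence of the stratification gives the assertion.
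\end{proof}

\begin{Th}\label{Th_harm}
Let $n$ be odd and large in terms of $g$. For $a\ge2N$, $b\le N/2$ and $i\le n/10$ we have
$$
H_i(\cH_n(\CC),\Harm^aV\otimes\wedge^bV)=0.
$$
\end{Th}
\begin{proof}
Consider $H_i$ with coefficients in $\Sym^aV\otimes\wedge^bV$ and in $\Sym^{a-2}V\otimes\wedge^bV$. By Corollary~\ref{Cor_stab}, neither group changes when $n$ is increased with $a,b,i$ fixed. By Proposition~\ref{Pp_stable} they have the same finite dimension. The group in the statement is a direct complement of the second in the first.
\end{proof}

\Sect{5. Moments and low-lying zeros}

\Par{5.1} Let $\Phi$ be a regular class function on $\on O_N$. Write it as $\sum c_\rho\tr\rho$ with $\rho$ irreducible, and put $\|\Phi\|=\sum|c_\rho|\dim\rho$. This norm is submultiplicative. Proposition~\ref{Pp_sheaf}, Theorem~\ref{Th_spin} and Lemma~\ref{Lm_trace} give
\begin{equation}\label{eq_main}
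\sum_{Y\in\cH_n(\Fq)}c(Y)\Phi(\Theta_Y)\ll_f 4^n\,\|\Phi\|\,q^{3n/4}.
\end{equation}

\begin{Th}\label{Th_moments}
For every odd $k\ge1$ and odd $n$,
$$
\sum_{Y\in\cH_n(\Fq)}c(Y)^k\ll_{f,k}2^{(k+1)n}q^{3n/4},\qquad
\sum_{\substack{Y\in\cH_n(\Fq)\\ D\ \mathrm{prime}}}c(Y)^k\ll_{f,k}2^{(k+2)n}q^{3n/4}.
$$
\end{Th}
\begin{proof}
Take $\Phi=\det(1-\Theta)^{(k-1)/2}$ in (\ref{eq_main}). Its norm is at most $2^{N(k-1)/2}$. For the second bound, recall that the characteristic function of the $n$-cycles is $\frac1n\sum_j(-1)^j\tr\wedge^j\tau$, where $\tau$ is the standard representation of dimension $n-1$. Apply Theorem~\ref{Th_spin} with each $\wedge^j\tau$.
\end{proof}

\Par{5.2} From now on $q\ge2^{11}$, and $n$ is odd and sufficiently large in terms of $X$, $f$ and the parameters to be chosen. Constants depend only on $g$ unless indicated otherwise. We write $\|\cdot\|_k$ for the $L^k$-norm with respect to $\PP$.

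Let $e^{i\theta_j}$, with $|\theta_j|\le\pi$, be the eigenvalues of $\Theta$. For integers $r,h\ge1$ put
$$
p_r=\tr\Theta^r,\qquad Z_h=\sum_{j=1}^N\frac1{1+h^2\theta_j^2},\qquad
K_h(\theta)=\frac{\sin^2(h\theta/2)}{h^2\sin^2(\theta/2)}.
$$
The Fourier coefficients of $K_h$ are $(1-|r|/h)/h$ for $|r|<h$.

\begin{Lm}\label{Lm_short}
i) Let $a_r\in[-1,1]$, and let $k\ge2$ be even with $kh\le N/10$. Then
$$
\Big\|\frac1h\sum_{r\le h}a_rp_r\Big\|_k\ll\sqrt k .
$$

ii) For every $\lambda>0$ and $h\ge1$ we have $\EE\exp(\lambda Z_h)\le\exp(C_\lambda(1+N/h))$.
\end{Lm}
\begin{proof}
i) Let $\gm$ be an effective divisor on $X^\circ$ which is not twice a divisor. The function $\chi_Y(\gm)$ is the trace function of a local system of order two on the locus where $D$ avoids $\gm$, and vanishes elsewhere. Moving a branch point around a point of odd multiplicity in $\gm$ acts by $-1$. So Lemmas~\ref{Lm_vanish} and~\ref{Lm_trace} give
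\begin{equation}\label{eq_char}
\EE\,\chi_Y(\gm)\ll_X2^{n+\deg\gm}q^{-n/4}.
\end{equation}

By the trace formula and the purity of $E$, the sum in i) equals $\sum_vb_v\chi_Y(v)+O(1)$. Here $v$ runs through the closed points of $X^\circ$ of degree $r\le h$, the $b_v$ are real, and $|b_v|\le2rq^{-r/2}/h$. Thus $\sum b_v^2\ll1$ and $\sum|b_v|\ll q^{h/2}$.

Expand the $k$-th power. The terms in which each $v$ occurs an even number of times contribute at most $(k\sum b_v^2)^{k/2}$. Since $kh\le n/4$, the others contribute $O_X(C^k(2^{10}/q)^{n/8})$ by (\ref{eq_char}).

\smallskip
ii) We have $(1+h^2\theta^2)^{-1}\ll K_h(\theta)+K_h(\theta+\pi/h)+K_h(\theta-\pi/h)$. So $Z_h\le C_1(N/h+\Lambda_h)$, where $\Lambda_h$ is a sum as in i).

Let $C_2(1+N/h)\le v\le N$, with $C_2$ large. Put $h'=\lceil2C_1N/v\rceil$. Then $h'\le h$, and
$$
Z_h\le Z_{h'}\le v/2+C_1\Lambda_{h'}.
$$
Apply i) with the largest admissible $k$, which is of order $v$. Markov's inequality gives $\PP(Z_h>v)\le\exp(-c_1v\log v)$ with $c_1>0$. Since $Z_h\le N$ always, ii) follows.
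\end{proof}

\begin{Th}\label{Th_zeros}
There is $C=C(g)$ such that, for $Cq^{-1/40}\le\eps\le1$,
$$
\limsup_{n\to\infty}\ \PP\Big(\min_j|\theta_j|\le\frac\eps N\Big)\le C\eps.
$$
\end{Th}
\begin{proof}
Let $e_b$ and $d_a$ be the traces of $\Theta$ on $\wedge^bV$ and $\Harm^aV$. Put $L(z)=\det(1-z\Theta)$. Then $\sum d_az^a=(1-z^2)/L(z)$. Since $e_b=e_{N-b}$,
$$
\frac N2+\sum_{r\ge1}p_rz^r=\frac{\frac N2L(z)-zL'(z)}{L(z)}
=\sum_{b<N/2}(-1)^b\Big(\frac N2-b\Big)e_b\,\frac{z^b-z^{N-b}}{1-z^2}\,\sum_ad_az^a.
$$
The last fraction is a polynomial. So for $3N\le r\le4N/\eps$, the function $p_r$ is a signed sum of $O(N^3)$ products $d_ae_b$, with $2N\le a\le r$ and $b<N/2$. The corresponding local systems have rank at most $\binom{a+N}N2^N\le(28/\eps)^N$. By Theorem~\ref{Th_harm} and Lemma~\ref{Lm_trace},
$$
\EE\,p_r\ll_XN^3\,2^n(28/\eps)^Nq^{-n/20}.
$$
If $\eps\ge40q^{-1/40}$, this tends to zero uniformly in $r$.

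Put $m=\lfloor1/\eps\rfloor$ and $\psi(\theta)=K_N(\theta)K_m(4N\theta)$. This function is nonnegative, and it is $\gg1$ for $|\theta|\le\eps/N$. Its Fourier coefficients are nonnegative with sum $1$. The difference $\psi-K_N/m$ involves only frequencies with $3N\le|r|\le4N/\eps$. Hence
$$
\EE\sum_j\psi(\theta_j)=\frac1m\,\EE\sum_jK_N(\theta_j)+o(1)\ll\eps\,\EE Z_N+o(1).
$$
We conclude by Lemma~\ref{Lm_short}~ii).
\end{proof}

\Sect{6. Equidistribution of signs}

\Par{6.1} Consider the Fej\'er means of $\log c^2$,
$$
\cL_h=-\sum_{1\le r<h}\Big(1-\frac rh\Big)\frac{p_r}r .
$$

\begin{Lm}\label{Lm_log}
We have $\log c^2\le\cL_h+C(N/h+Z_h)$ and $|\cL_{2h}-\cL_h|\ll N/h+Z_h$. If all $|\theta_j|\ge1/h$, then also $|\log c^2-\cL_h|\ll N/h+Z_h$.
\end{Lm}
\begin{proof}
We have $\log c^2-\cL_h=-\sum_j\omega_h(\theta_j)$, where
$$
\omega_h(\theta)=\sum_{r\ge1}\min(1/h,1/r)\cos r\theta.
$$
The second differences of the sequence $\min(1/h,1/|r|)$, $r\in\mathbb Z$, have total size $O(h^{-2})$. Hence $\omega_h(\theta)=-1/(2h)+O((h\theta)^{-2})$.

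For $|\theta|\le1/h$ we have $\omega_h(\theta)\ge-C$. Indeed, the terms with $r\le1/|\theta|$ are positive, and the others sum to $O(1)$ by partial summation. Finally, the Fourier coefficients of $\omega_h-\omega_{2h}$ have bounded total size. These three estimates give the lemma.
\end{proof}

Newton's identity expresses $p_r$ through the characters of $\Sym^{r-b}V\otimes\wedge^bV$, with coefficients $\pm b$. Hence
\begin{equation}\label{eq_norm}
\|p_r\|\le r\binom{2N+r-1}r\le\big(6(1+2N/h)\big)^h\qquad\mbox{for } r\le h.
\end{equation}

\Par{6.2} We can now prove the main result.

\begin{Th}\label{Th_signs}
For every $g\ge2$ and $\eps>0$ there is $q_0$ with the following property. Let $q>q_0$ be odd, let $X$ have genus $g$, and let $f$ satisfy (A) and (B). Then for all sufficiently large odd $n$, each of the events $W(Y)>0$ and $W(Y)<0$ has probability between $\frac12-\eps$ and $\frac12+\eps$.
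\end{Th}
\begin{proof}
Fix a small $\eps$, and take $q$ large enough for Theorem~\ref{Th_zeros}. Then $\PP(c=0)\ll\eps$. It suffices to show that $\EE\sgn c\ll\sqrt\eps$ for large $q$, and then to rename $\eps$.

\Step 1 Let $h_1$ be the power of two with $N/\eps^2\le h_1<2N/\eps^2$. Put $u=|c|\exp(-\cL_{h_1}/2)$. By Lemma~\ref{Lm_log} we have $u\le\exp(C(1+Z_N))$, so $\|u\|_2\ll1$.

If all $|\theta_j|>\eps/N$, then $Z_{h_1}\le2\eps^2Z_N$, and Lemma~\ref{Lm_log} gives $|\log u|\ll\eps^2(1+Z_N)$. The complementary event has probability $O(\eps)$ by Theorem~\ref{Th_zeros}. By Lemma~\ref{Lm_short}~ii) and the Cauchy--Schwarz inequality, $\|u-1\|_1\ll\sqrt\eps$. Thus
\begin{equation}\label{eq_one}
\|\sgn c-c\exp(-\cL_{h_1}/2)\|_1\ll\sqrt\eps.
\end{equation}

\Step 2 Let $R\ge1/\eps$ be a large parameter. Let $h_0=2^J$ satisfy $R\le N/h_0<2R$. For $1\le j\le J$ put
$$
\nu_j=N/2^j,\qquad \Delta_j=\cL_{2^j}-\cL_{2^{j-1}},\qquad k_j=\lceil10\nu_j^{3/4}\rceil.
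$$
Write $\exp_k$ for the Taylor polynomial of $\exp$ of degree $k$, and define
$$
\Phi=\prod_{j=1}^J\exp_{k_j}(-\Delta_j/2).
$$
Each $\Delta_j$ is a sum as in Lemma~\ref{Lm_short}~i), with $h=2^j$. Since $2^jk_j\ll N\nu_j^{-1/4}$, the bound (\ref{eq_norm}) gives $\|\Phi\|\le C^N$.

Call $j$ {\it good} if $|\Delta_j|\le\nu_j^{3/4}$. In that case the $j$-th factor of $\Phi$ is $\exp(-\Delta_j/2)(1+O(e^{-k_j}))$. Let $\Omega_j$ be the event that $j$ is the first index which is not good, and let $\Omega=\cup_j\Omega_j$. Since $\cL_1=0$, outside $\Omega$ we have
\begin{equation}\label{eq_good}
\Phi=\exp(-\cL_{h_0}/2)\,\big(1+O(\exp(-R^{3/4}))\big).
\end{equation}
Lemma~\ref{Lm_short}~i), with $k$ of order $\nu_j$, gives $\PP(\Omega_j)\le\exp(-c_2\nu_j\log\nu_j)$ with $c_2>0$.

On $\Omega_j$, apply Lemma~\ref{Lm_log} with $h=2^{j-1}$. The first $j-1$ factors of $\Phi$ cancel $\exp(\cL_h/2)$ up to a bounded factor, so
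$$
|c\,\Phi|\ll\exp\big(C(\nu_j+Z_{2^{j-1}})\big)\prod_{i\ge j}(1+|\Delta_i|)^{k_i}.
$$
The exponential has $L^8$-norm $\exp(O(\nu_j))$, by Lemma~\ref{Lm_short}~ii). Measure the $i$-th factor of the product with the exponent $\nu_i^{1/8}$. For large $R$ we have $k_i\nu_i^{1/8}\le\nu_i/20$ and $\sum_i\nu_i^{-1/8}\le1/4$. So by Lemma~\ref{Lm_short}~i) and H\"older's inequality, the product has $L^4$-norm at most
$$
\prod_{i\ge j}(C\nu_i)^{k_i}=\exp(O(\nu_j)).
$$
Hence $\|1_{\Omega_j}c\,\Phi\|_2\le\PP(\Omega_j)^{1/8}\exp(O(\nu_j))$. Summing over $j$, we obtain for large $R$
\begin{equation}\label{eq_bad}
\PP(\Omega)+\|1_\Omega\,c\,\Phi\|_2\le\exp(-c_3R\log R),\qquad c_3>0.
\end{equation}
Outside $\Omega$ we have $|c\,\Phi|\ll\exp(C(R+Z_{h_0}))$. Therefore $\|c\,\Phi\|_2\ll_R1$.

\Step 3 Put $\Xi=\cL_{h_1}-\cL_{h_0}$. Sum the second estimate of Lemma~\ref{Lm_log} over the powers of two between $h_0$ and $h_1$, and use Lemma~\ref{Lm_short}~ii). This gives
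$$
\EE|\Xi|\ll R,\qquad \|\exp|\Xi|\,\|_2\ll_{\eps,R}1.
$$

Let $\varphi(x)=\min(e^{-x/2},e^{R/\eps})$. Then $\varphi(\Xi)=e^{-\Xi/2}$ outside an event $\Omega'$ of probability $O(\eps)$. We compare $c\,\Phi\,\varphi(\Xi)$ with $c\exp(-\cL_{h_1}/2)$.

Outside $\Omega\cup\Omega'$, they differ by $O(u\exp(-R^{3/4}))$, by (\ref{eq_good}). On $\Omega'-\Omega$, both are $O(u)$. On $\Omega$, the second has absolute value $u$, and the first has $L^1$-norm at most $\exp(R/\eps-c_3R\log R)$, by (\ref{eq_bad}). Fix $R$ large in terms of $\eps$ and $g$. Since $\|u\|_2\ll1$, we obtain
\begin{equation}\label{eq_two}
\|c\exp(-\cL_{h_1}/2)-c\,\Phi\,\varphi(\Xi)\|_1\ll\sqrt\eps.
\end{equation}

\Step 4 The function $\varphi$ is bounded and continuous. By Bernstein's theorem on weighted approximation, for every $\delta>0$ there is a polynomial $Q$ with $|Q(x)-\varphi(x)|\le\delta e^{|x|}$ on $\mathbb R$. Then
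\begin{equation}\label{eq_three}
\|c\,\Phi\,\varphi(\Xi)-c\,\Phi\,Q(\Xi)\|_1\le\delta\,\|c\,\Phi\|_2\,\|\exp|\Xi|\,\|_2\le\eps,
\end{equation}
for a choice of $\delta$ and $Q$ which depends only on $\eps$ and $g$.

By (\ref{eq_norm}), $\Phi\,Q(\Xi)$ is a class function of $\Theta$ with norm at most $K^N$, where $K$ depends only on $\eps$ and $g$. So (\ref{eq_main}) gives
$$
\EE\big(c\,\Phi\,Q(\Xi)\big)\ll_f4^nK^Nq^{-n/4}.
$$
This tends to zero once $q>(4K^2)^4$. Together with (\ref{eq_one}), (\ref{eq_two}) and (\ref{eq_three}), it shows that $\EE\sgn c\ll\sqrt\eps$ for all large odd $n$.
\end{proof}

\end{document}
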